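# Polynomial equidistribution on translation prisms and effective weak mixing of rational billiards

Claude

*Autonomous unpublished manuscript*

**Abstract.** Athreya, Bédaride, Hooper and Hubert proved that the billiard in a right prism over a rational polygon is uniquely ergodic in almost every direction. They asked for a quantitative version for lattice surfaces and regular prisms. We prove a polynomial rate for every rational polygon. We also determine exactly which translation surfaces have such a rate for all vertical speeds at once: those whose tautological plane satisfies a Diophantine condition. On these surfaces the flow is polynomially weakly mixing outside a set of directions of Hausdorff dimension less than one. On all other surfaces it is polynomially weakly mixing in no direction. Non-arithmetic lattice surfaces satisfy the condition, which solves a problem of Forni.

## 1. Introduction

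Let $S=(X,\omega)$ be a translation surface of area one, with $\omega=dx+i\,dy$. Let $\Sigma$ be its set of zeros (one marked point if $S$ is a torus), and let $\phi_t=\phi^\theta_t$ be the unit-speed flow in direction $\theta$. The *prism flow* on $S\times\mathbb R/\mathbb Z$ is
$$\Phi_t^{\theta,s}(z,\zeta)=(\phi^\theta_tz,\ \zeta+st).$$
Write $H=H^1(S;\mathbb R)$ and $H_{\mathbb Z}=H^1(S;\mathbb Z)$. The *tautological plane* $\mathcal T\subset H$ is the span of $[dx]$ and $[dy]$.

Put $\|f\|_{\rm Lip}=\sup|f|+\operatorname{Lip}(f)$ and
$$I_T^\lambda f(z)=\int_0^Te^{2\pi i\lambda t}f(\phi_tz)\,dt,\qquad \mathcal E_\theta(\lambda,T)=\sup_{f,z}\frac{|I_T^\lambda f(z)|}{T}.$$
The supremum is over $f$ with $\int f=0$ and $\|f\|_{\rm Lip}\le1$. Here and below, pointwise estimates concern **every** point whose orbit is defined up to time $T$.

The flow is *polynomially weakly mixing* if there are $C,\alpha>0$ such that, for all Lipschitz $f$ of mean zero and all $T\ge1$,
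$$\frac1T\int_0^T|\langle f\circ\phi_t,f\rangle|^2\,dt\le C\|f\|_{\rm Lip}^4T^{-\alpha}.$$

### Previously known results

For a given surface, the known results on weak mixing and on prism flows give no rate.

- Athreya, Bédaride, Hooper and Hubert [ABHH, Theorem 1.1] prove unique ergodicity of the billiard in a right prism over a rational polygon for almost every $(\theta,s)$.
- Avila and Delecroix [AD] prove weak mixing on non-arithmetic lattice surfaces, outside a set of directions of dimension less than one.
- Arana-Herrera, Chaika and Forni [ACF] prove that weak mixing holds in almost every direction if and only if $\mathcal T\cap H_{\mathbb Z}=\{0\}$. In that case $\Phi^{\theta,s}$ is uniquely ergodic for almost every $\theta$ and every $s>0$ [ABHH, §1.4].

Polynomial rates are due to Forni [F2] and to Bufetov and Solomyak [BS]. They hold for *almost every* surface in a stratum of genus at least two, or in an orbit closure of rank at least two. They do not apply to a prescribed polygon or to rank one.

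Polynomial weak mixing on non-arithmetic lattice surfaces is Problem 2.23 in Forni's survey [F3]. The corresponding question for prisms is posed in [ABHH, §1.4].

### New results

Call $S$ **Diophantine** if there are $c,\kappa>0$ such that
$$\operatorname{dist}(m,\mathcal T)\ge c\|m\|^{-\kappa}\qquad\text{for all } m\in H_{\mathbb Z}\setminus\{0\}.\tag{D}$$

**Theorem A.** *For a translation surface $S$ the following are equivalent.*

**(a)** *$S$ is Diophantine.*

**(b)** *There is $\alpha>0$ such that, for every $\theta$ outside a set of Hausdorff dimension less than one, there is $C_\theta$ with*
$$\left|\frac1T\int_0^TF(\Phi^{\theta,s}_t(z,\zeta))\,dt-\int F\right|\le C_\theta\|F\|_{\rm Lip}\Big(T^{-\alpha}+\frac1{|s|T}\Big)$$
*for every $s\neq0$, every Lipschitz $F$, every $(z,\zeta)$ and every $T\ge1$.*

**(c)** *There is $\alpha>0$ such that, for every $\theta$ outside a set of Hausdorff dimension less than one, $\sup_{\lambda\in\mathbb R}\mathcal E_\theta(\lambda,T)\le C_\theta T^{-\alpha}$ for all $T\geq 1$.*

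**(d)** *The flow is polynomially weakly mixing outside a set of directions of Hausdorff dimension less than one.*

**(e)** *The flow is polynomially weakly mixing in at least one direction.*

**Corollary B.** *Statements (a)–(e) hold for:*

1. *every non-arithmetic lattice surface, including the unfolding of the regular $n$-gon for $n\ne3,4,6$;*
2. *the unfolding of every rational polygon whose angles are not all multiples of $\pi/4$ and not all multiples of $\pi/6$;*
3. *every surface with algebraic absolute periods and $\mathcal T\cap H_{\mathbb Z}=\{0\}$.*

If a small set of speeds is excluded, no hypothesis on $S$ is needed.

**Theorem C.** *Let $S$ be any translation surface. There is $\alpha>0$ such that, for every $\theta$ outside a set of Hausdorff dimension less than one, and every $s$ outside a set (depending on $\theta$) of Hausdorff dimension at most $1/2$, the left side in (b) is at most $C_{\theta,s}\|F\|_{\rm Lip}T^{-\alpha}$.*

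The billiard in $P\times[0,1]$ unfolds to a prism flow, and the folding map is Lipschitz and preserves normalized volume. So Theorem C gives a polynomial rate in [ABHH, Theorem 1.1(1)] for every rational polygon. Theorem A and Corollary B answer the two questions above.

The exceptional set of directions can have positive dimension, for example for the regular pentagon [AD]. Our exponents are not explicit.

### Method

Section 2 bounds $I^\lambda_Tf$ by counting the times at which $\lambda[dy]$ is far from $H_{\mathbb Z}$ along the Teichmüller geodesic. This is a version of the quantitative Veech criteria of [F2, BS], with a short direct proof.

Section 3 shows that vectors transverse to $\mathcal T$, in a suitable rational subbundle, grow on average. The use of this growth goes back to [AD, CF, ACF].

The difficulty is that $\lambda$ may depend on the direction. The main new step, in Section 4, treats a frequency that may be readjusted at each step of the renormalization using only the past. We build a Margulis function from the lattice points, rational lines and rational planes that are very close to $\mathcal T$. It satisfies a system of inequalities in the spirit of Eskin, Margulis and Mozes [EMaMo].

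Section 5 reduces arbitrary frequencies to these by a count of Erdős–Kahane type, as in [AF, BS].

## 2. A criterion for cancellation

Fix $\delta>0$ and a compact subset $\mathcal K$ of a stratum of area-one surfaces. In this section constants depend only on $\mathcal K$ and $\delta$. We write $\operatorname{dist}_Z$ for distance in the Hodge norm of a surface $Z$.

We use Nečas's inequality [GR, Ch. I, §2]: on a bounded connected Lipschitz domain $U\subset\mathbb R^2$, every $u\in L^2(U)$ satisfies
$$\inf_{c\in\mathbb C}\|u-c\|_{L^2(U)}\le C_U\|\nabla u\|_{H^{-1}(U)}.$$

**Lemma 2.1.** *Let $Z\in\mathcal K$ and $\mu\in\mathbb R$. Put $D_1=\partial_x$ and $D_2=\partial_y+2\pi i\mu$. Suppose that $u\in L^2(Z)$ satisfies, as a distribution on $Z\setminus\Sigma$,*
$$D_ju=F_{j0}+D_1F_{j1}+D_2F_{j2}\quad(j=1,2),\qquad \|F_{jl}\|_2\le\eta.$$
*Assume either that $\operatorname{dist}_Z(\mu[dy],H_{\mathbb Z})\ge\delta$, or that $\mu=0$ and $\int u=0$. Then $\|u\|_2\le C\eta$.*

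*Proof.* Cover $\mathcal K$ by finitely many small period charts, in each of which a triangulation by saddle connections persists. Then $Z$ is triangulated by triangles from a compact family. Add a disc of fixed small radius at the midpoint of each edge, and call the open triangles and discs *cells*. By affine changes of variable, the Nečas constants of all cells are uniformly bounded.

On each cell $U$ choose a primitive $y_U$ of $dy$. Multiplication by $e^{2\pi i\mu y_U}$ turns $D_1,D_2$ into $\partial_x,\partial_y$ and preserves $L^2$ norms. So there are constants $c_U$ with
$$\|u-c_Ue^{-2\pi i\mu y_U}\|_{L^2(U)}\le C\eta,$$
where $C$ does not depend on $\mu$.

Overlapping cells $U,U'$ share a half-disc, on which $y_U-y_{U'}$ is constant. Hence
$$|c_U-c_{U'}e^{2\pi i\mu(y_U-y_{U'})}|\le C\eta.$$
In particular all the $|c_U|$ agree up to $C\eta$. Following a closed chain of cells of bounded length, representing a homology class $\gamma$, gives
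$$|c_U|\,\big|e^{2\pi i\mu\int_\gamma dy}-1\big|\le C\eta.$$

In each chart fix a basis of $H_1(Z;\mathbb Z)$ represented by such chains. The dual basis has bounded Hodge norm. So in the first case some basis element $\gamma$ has $\operatorname{dist}(\mu\int_\gamma dy,\mathbb Z)\ge\delta/C$, and $|c_U|\le C\eta$ follows. In the second case the $c_U$ themselves agree up to $C\eta$, and $\int u=0$ gives the same bound. ∎

**Proposition 2.2.** *Consider the vertical flow on a surface $Y$, and let $g_t=\operatorname{diag}(e^t,e^{-t})$. Suppose that*
$$0\le t_1<\dots<t_{4n}\le\log T,\qquad t_{j+1}-t_j\ge1,\qquad g_{t_j}Y\in\mathcal K.$$
*Assume either that $\lambda=0$, or that $\operatorname{dist}_{g_{t_j}Y}(\lambda[dy_Y],H_{\mathbb Z})\ge\delta$ for all $j$. Then $\mathcal E(\lambda,T)\le Ce^{-cn}$.*

*Proof.* Let $\int f=0$ and $\|f\|_{\rm Lip}\le1$.

*Step 1: an energy decays.* Put $D=\partial_y+2\pi i\lambda$ and
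$$E(t)=\inf_{v\in C_c^\infty(Y\setminus\Sigma)}\Big(\|f-Dv\|_2^2+e^{-4t}\|\partial_xv\|_2^2\Big)\le1.$$
Fix $t=t_j$. The operators $D_1=e^{-t}\partial_x$ and $D_2=e^tD$ are those of Lemma 2.1 for $Z=g_tY$ and $\mu=e^t\lambda$. Note that $\mu[dy_Z]=\lambda[dy_Y]$.

Substituting $v=e^tw$ shows that $E(t)=\|\varphi\|_2^2+\|\psi\|_2^2$, where $(\varphi,\psi)$ is the element of least norm in the $L^2$ closure of
$$\{(f-D_2w,\,-D_1w):w\in C_c^\infty(Y\setminus\Sigma)\}.$$
The operators $D_1,D_2$ commute and are formally skew-adjoint. Commutation and minimality give, respectively,
$$D_1\varphi=D_1f+D_2\psi,\qquad D_2\varphi=-D_1\psi.$$
If $\lambda=0$, then also $\int\varphi=0$. Lemma 2.1 gives $\|\varphi\|_2\le C(\|\psi\|_2+e^{-t})$, so
$$E(t)\le C'(\|\psi\|_2^2+e^{-2t}).$$
Using a minimizing sequence for $E(t_j)$ at time $t_{j+1}$, we get
$$E(t_{j+1})\le\|\varphi\|_2^2+e^{-4}\|\psi\|_2^2\le\Big(1-\frac1{2C'}\Big)E(t_j)+e^{-2t_j}.$$
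Since $t_j\ge j-1$, it follows that $E(t_n)\le Ce^{-2cn}$ for some $c\in(0,1]$.

*Step 2: an $L^2$ bound.* At $t=t_n$ choose a nearly minimizing $v=e^tw$. Then $\|f-Dv\|_2\le Ce^{-cn}$, and $D_1w$ and $D_2w$ are bounded in $L^2$. If $\lambda=0$, subtract from $w$ its mean. Lemma 2.1 gives $\|v\|_2\le Ce^{t_n}$.

Put $T_1=e^{t_{2n}}$. Since $I^\lambda_{T_1}(Dv)=e^{2\pi i\lambda T_1}v\circ\phi_{T_1}-v$, we obtain
$$\|I^\lambda_{T_1}f\|_2\le CT_1e^{-cn}+Ce^{t_n}\le CT_1e^{-cn}.$$

*Step 3: a pointwise bound.* There is $\ell\in(0,1)$ such that, on every surface in $\mathcal K$, each vertical segment of length $\ell$ avoiding $\Sigma$ is a side of a flat square whose interior is embedded and avoids $\Sigma$. Indeed, take $\ell$ much smaller than the shortest saddle connection, and near a cone point put the square on the side facing away from it.

So every orbit segment in $Y$ of length $T_2=\ell e^{t_{3n}}$ is a side of an embedded rectangle of width $\ell e^{-t_{3n}}$ and area $\ell^2$. Let $z$ be its initial point. For almost every $z'$ in the base of the rectangle,
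$$|I^\lambda_{T_2}f(z)|\le|I^\lambda_{T_2}f(z')|+T_2e^{-t_{3n}}\le\frac1{T_1}\int_0^{T_2}|I^\lambda_{T_1}f(\phi_tz')|\,dt+2T_1+T_2e^{-t_{3n}}.$$
Averaging over $z'$ gives
$$\frac{|I^\lambda_{T_2}f(z)|}{T_2}\le\frac{\|I^\lambda_{T_1}f\|_2}{\ell^2T_1}+\frac{2T_1}{T_2}+e^{-t_{3n}}\le Ce^{-cn}.$$
Finally, cut an orbit of length $T$ into pieces of length $T_2$. The remainder has length at most $T_2\le e^{-n}T$. ∎

## 3. Expansion transverse to the tautological plane

In this section $S$ is arbitrary. Let $G=SL_2(\mathbb R)$, let $k_\theta$ denote rotations, and put $u_r=\begin{pmatrix}1&r\\0&1\end{pmatrix}$. For a function $\psi$ on $G$ define
$$A_t\psi(a)=\frac1{2\pi}\int_0^{2\pi}\psi(g_tk_\theta a)\,d\theta.$$

### The Hodge norm

For $a\in G$, the surface $aS$ is the same topological surface with the forms $(dx_a,dy_a)^{\mathsf T}=a(dx,dy)^{\mathsf T}$. Let $\|\cdot\|_a$ be its Hodge norm on $H$.

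The classes $[dx_a],[dy_a]$ form an orthonormal basis of $\mathcal T$. The orthogonal complement $\mathcal T^\perp$ is the symplectic complement, so it does not depend on $a$. We write $m=m_{\mathcal T}+m_0$ for the splitting $H=\mathcal T\oplus\mathcal T^\perp$.

Harmonic forms minimize the $L^2$ norm in their class, so
$$\|b\|^{-1}\|v\|_a\le\|v\|_{ba}\le\|b\|\,\|v\|_a\qquad(b\in G).\tag{3.1}$$
The next lemma contains what we need from Forni's variational formulas [F1].

**Lemma 3.1.**

1. *If $0\ne v\in\mathcal T^\perp$, then $\|v\|_{g_1a}>e^{-1}\|v\|_a$.*
2. *If $0\ne v\in H$, then $a\mapsto\|v\|_a^{-2}$ is real-analytic and superharmonic on the hyperbolic plane $SO(2)\backslash G$.*

*Proof.* (1) Let $p\,dx_{g_1a}+q\,dy_{g_1a}$ be the harmonic representative of $v$ on $g_1aS$. Then
$$\|v\|_a^2\le\int(e^2p^2+e^{-2}q^2)\le e^2\|v\|_{g_1a}^2.$$
Equality forces $q=0$. As $p-iq$ is holomorphic off $\Sigma$, the function $p$ is then constant, so $v\in\mathcal T$.

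(2) Choose a real symplectic basis of homology such that $v$ vanishes on its first half. Let $\mathbf v$ be the vector of values of $v$ on the second half. The period matrix $\Pi$ in this basis is holomorphic on the Teichmüller disc. The Riemann bilinear relations give $\|v\|^2=\mathbf v^{\mathsf T}(\operatorname{Im}\Pi)^{-1}\mathbf v$. Hence
$$\|v\|^{-2}=\min\{\xi^{\mathsf T}(\operatorname{Im}\Pi)\xi:\ \xi\text{ real},\ \xi\cdot\mathbf v=1\}$$
is a minimum of harmonic functions. ∎

### A rational subbundle and a height function

We use the following published results.

- **[EMM, Theorems 2.1 and 2.2].** The orbit closure $\mathcal M=\overline{GS}$ is an affine invariant submanifold, with an ergodic invariant probability measure. Every closed $G$-invariant set is a finite union of affine invariant submanifolds.
- **[W, Theorem 1.5].** Let $W$ be the real part of the sum of the Galois conjugates of $p(T\mathcal M)$, the projection of the tangent bundle to absolute cohomology. It is a flat subbundle defined over $\mathbb Q$. By construction it contains the tautological plane.
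- **[Fi, Corollary 1.3].** The Kontsevich–Zorich cocycle has no zero exponents in $W$.
- **[EMM, Proposition 2.13].** For an affine invariant submanifold $\mathcal N$, possibly empty, there is a rotation-invariant function $f_{\mathcal N}\ge1$ on the stratum that is finite exactly off $\mathcal N$. Its sublevel sets are relatively compact in the complement of $\mathcal N$, and it satisfies (β2) and (β3) below.

Along the orbit of $S$ we regard $W$ as a fixed subspace of $H$. Then $\Lambda=W\cap H_{\mathbb Z}$ is a lattice in $W$, and $W=\mathcal T\oplus W_0$ with $W_0=W\cap\mathcal T^\perp$.

Let $\mathcal Z\subset\mathcal M$ be the set of surfaces $Y$ for which some nonzero vector of $W$ has constant Hodge norm along $GY$. If $\mathcal M$ is only immersed, add its self-intersection locus, which is closed, invariant and null. The set $\mathcal Z$ is closed and $G$-invariant. It is null by [Fi] and Oseledets' theorem. Since $GS$ is dense in $\mathcal M$, it misses $\mathcal Z$.

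Write $\mathcal Z=\mathcal N_1\cup\dots\cup\mathcal N_j$ and set $\beta(a)=(2f_\emptyset+\sum_i f_{\mathcal N_i})(aS)$. Then $\beta:G\to[2,\infty)$ is left $SO(2)$-invariant and has these properties.

- **(β1)** Each set $\{aS:\beta(a)\le M\}$ is relatively compact in $\mathcal M\setminus\mathcal Z$.
- **(β2)** The ratio $\beta(ba)/\beta(a)$ is bounded, uniformly in $a$, for $b$ in any compact subset of $G$.
- **(β3)** $A_t\beta\le c(t)\beta+B_0$ for $t\ge0$, where $c(t)$ is bounded and tends to $0$ as $t\to\infty$.

In particular $A_t\beta\le C\beta$ for all $t\ge0$.

**Lemma 3.2.** *There is $D_0$ such that, for every $a$, in some basis of $\Lambda$ the norm $\|\cdot\|_a$ on $W$ is within a factor $\beta(a)^{D_0}$ of the standard Euclidean norm.*

*Proof.* Fix $t$ with $c(t)\le1/4$. If $\beta(a)>4B_0$, then $\beta(g_tk_\theta a)\le\beta(a)/2$ for some $\theta$. After at most $\log_2\beta(a)$ such moves we reach $\{\beta\le4B_0\}$. There the claim holds with a constant factor, by (β1). Each move distorts the norm by at most $e^t$. Constants are absorbed because $\beta\ge2$. ∎

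**Lemma 3.3.** *Let $\nu(a)$ be either $\|v\|_a$ with $0\ne v\in W_0$, or the operator norm $\|L\|_a$ with $0\ne L\in\operatorname{Hom}(\mathcal T,W_0)$. Then*
$$A_t\big[(\nu/\beta)^{-1/8}\big]\le\eta(t)\,(\nu/\beta)^{-1/8},$$
*where $\eta(t)\to0$ as $t\to\infty$, and $\eta$ does not depend on $v$ or $L$.*

*Proof.* We claim that the ratio $A_t[\nu^{-1/4}]/\nu^{-1/4}$ is uniformly bounded, and tends to zero uniformly on each set $\{\beta\le M\}$.

The claim suffices. By Cauchy–Schwarz and Jensen,
$$A_t\big[(\nu/\beta)^{-1/8}\big]\le(A_t\beta)^{1/8}\big(A_t[\nu^{-1/4}]\big)^{1/2}.$$
So the ratio in the lemma is at most $C(c(t)+B_0/M)^{1/8}$ where $\beta>M$, and it tends to zero uniformly where $\beta\le M$. Let $t\to\infty$ and then $M\to\infty$.

*Vectors.* Put $\psi=\|v\|^{-1}$. Both $\psi^2$ and $\psi$ are superharmonic. Thus $A_t\psi$ is non-increasing in $t$, which gives boundedness by Jensen's inequality. Also
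$$A_1\psi\le(A_1\psi^2)^{1/2}\le\psi.$$
If equality holds throughout at a point, then $\psi^2$ is constant on a circle and has the same value at its centre. By the minimum principle and analyticity, it is then constant. This argument applies at every surface of $\mathcal M$, and off $\mathcal Z$ it excludes equality. By compactness, for each $M'$ there is $c\in(0,1)$, independent of $v$, with $A_1\psi\le(1-c)\psi$ on $\{\beta\le M'\}$.

Let $\beta(a)\le M$, normalize $\psi(a)=1$, and put $e_k=A_1^k\psi(a)$. On left $SO(2)$-invariant functions, $A_1^k$ is an average of operators $A_t$ with $0\le t\le k$. Hence $A_1^k\beta\le C\beta$, and
$$A_1^k[\psi1_{\beta>M'}](a)\le(A_1^k\psi^2(a))^{1/2}(CM/M')^{1/2}\le(CM/M')^{1/2}.$$
It follows that $e_{k+1}\le(1-c)e_k+c(CM/M')^{1/2}$. For $t\ge k$ we obtain
$$A_t\psi(a)\le e_k\le(1-c)^k+(CM/M')^{1/2}.$$
Take $M'$ large and then $k$ large, and apply Jensen's inequality.

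*Linear maps.* Put
$$\sigma_t(a)=\inf_{0\ne v\in\mathcal T^\perp}\frac{e^t\|v\|_{g_ta}}{\|v\|_a}\ge1.$$
The vector $w_\theta=[dx_{k_\theta a}]$ has norm $1$ at $a$ and norm $e^{-t}$ at $g_tk_\theta a$. Therefore, for a suitable $\theta_0$,
$$\|L\|_{g_tk_\theta a}\ge\sigma_t(k_\theta a)\|Lw_\theta\|_a\ge\sigma_t(k_\theta a)\,|\cos(\theta-\theta_0)|\,\|L\|_a.$$
By Cauchy–Schwarz, the ratio in the claim is at most $C(\int\sigma_t(k_\theta a)^{-1/2}d\theta)^{1/2}$. In particular it is bounded.

The function $\sigma_t$ is supermultiplicative along geodesics. By Lemma 3.1(1) and compactness, $\sigma_1\ge1+c$ on $\{\beta\le M'\}$ for some $c=c(M')>0$. Let $\beta(a)\le M$. By Markov's inequality, outside a set of $\theta$ of measure $CM/M'$, at least half of the integers $0\le j<\lfloor t\rfloor$ satisfy $\beta(g_jk_\theta a)\le M'$. For these $\theta$ we have $\sigma_t(k_\theta a)\ge(1+c)^{\lfloor t\rfloor/2}$. Take $M'$ large and then $t$ large. ∎

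### The horocycle as a random walk

Let $N\ge3$ be an integer and put $\tau=\log N$. Give $[0,1)$ Lebesgue measure and expand
$$r=\sum_{k\ge1}j_kN^{-2k},\qquad 0\le j_k<N^2.$$
Let $\mathbb E_k$ be conditional expectation given $j_1,\dots,j_k$. A process is *adapted* if its value at time $k$ depends only on these digits. Define
$$a_0=1,\qquad a_{k+1}=g_\tau u_{j_{k+1}N^{-2}}\,a_k.$$
Then
$$g_{k\tau}u_r=u_{r'}a_k\quad\text{for some }r'\in[0,1].\tag{3.2}$$
A subscript $k$ means evaluation at $a_k$. The class $h=[dy]$ satisfies $h=N^k[dy_{a_k}]$, so $\|h\|_k=N^k$.

For $x\in[0,1]$, the matrix $u_x$ is a bounded lower triangular matrix times a rotation $k_\theta$ with $|\tan\theta|=x$. Conjugation by $g_\tau$ keeps that lower triangular matrix bounded. So, for $x\in[jN^{-2},(j+1)N^{-2}]$, we have $g_\tau u_{jN^{-2}}=b\,g_\tau k_\theta$, with $b$ in a compact set independent of $N$.

By (3.1) and (β2), it follows that $\mathbb E_k\psi(a_{k+1})\le CA_\tau\psi(a_k)$ for $\psi=\beta$ and for $\psi=(\nu/\beta)^{-1/8}$, with $C$ independent of $N$. Thus, for large $N$,
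$$\mathbb E_k\beta_{k+1}\le\tfrac14\beta_k+C,\tag{3.3}$$
$$\mathbb E_k(\nu_{k+1}/\beta_{k+1})^{-1/8}\le\eta_N(\nu_k/\beta_k)^{-1/8},\qquad \eta_N\to0\text{ as }N\to\infty.\tag{3.4}$$

We also need a standard large deviation bound; compare [At].

**Lemma 3.4.** *Let $V_k\ge0$ be adapted, with $\mathbb E_kV_{k+1}\le\frac12V_k+B$. For $\varepsilon>0$ and all $M\ge M(B,\varepsilon)$,*
$$\mathbb P\big(\#\{0\le k<n:V_k>M\}\ge\varepsilon n\big)\le(1+V_0)e^{-\varepsilon n/10}.$$

*Proof.* Let $M\ge\max(1,4B)$. Then $\mathbb E_k(V_{k+1}+M)$ is at most $\frac78(V_k+M)$ if $V_k>M$, and it is always at most $(1+B/M)(V_k+M)$. If $X_n$ is the count in the statement, then
$$(V_n+M)(8/7)^{X_n}(1+B/M)^{-n}$$
is a supermartingale. Markov's inequality bounds the probability by $(1+V_0)(7/8)^{\varepsilon n}(1+B/M)^n$. Finally, $\log(8/7)>1/10$. ∎

## 4. Adapted frequencies stay away from the lattice

In this section $S$ satisfies (D). A **strategy** is an adapted real process $(\lambda_k)$ with $|\lambda_{k+1}-\lambda_k|\le N^{-k}$.

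**Proposition 4.1.** *For every sufficiently large $N$ there are $M_1,\delta_1,C_0>0$ with the following property. For every strategy and every $n$, outside a set of probability at most $C_0(1+|\lambda_0|)^{C_0}e^{-n/20}$, at least $n/2$ of the times $0\le k<n$ satisfy $\beta_k\le M_1$ and*
$$\|\lambda h-m\|_k>\delta_1\quad\text{for all }m\in\Lambda\setminus\{0\}\text{ and all }\lambda\text{ with }|\lambda-\lambda_k|\le N^{-k}.\tag{4.1}$$

The proof occupies the rest of this section.

### Three levels of rational objects

Suppose that a rational plane $P\subset W$ projects isomorphically onto $\mathcal T$. Then $P$ is the graph of a linear map $L_P:\mathcal T\to W_0$. Let $q_P$ be the covolume of the projection of $P\cap\Lambda$ to $\mathcal T$. It does not depend on $a$, since $\det a=1$.

Given $a\in G$ and $\lambda\in\mathbb R$, we assign a *size* $R\ge1$ and a *defect* $\Delta$ to three kinds of object.

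| Level | Object | Size $R$ | Defect $\Delta$ |
|---|---|---|---|
| 0 | $m\in\Lambda\setminus\{0\}$ | $1+\Vert\lambda h-m_{\mathcal T}\Vert_a$ | $\Vert m_0\Vert_a/\beta(a)$ |
| 1 | primitive $m\in\Lambda$, up to sign | $1+\Vert m_{\mathcal T}\Vert_a$ | $\Vert m_0\Vert_a/\beta(a)$ |
| 2 | a plane $P$ as above | $\max(q_P,q_P^{-1})$ | $\Vert L_P\Vert_a/\beta(a)$ |

All defects are positive, because $\mathcal T\cap\Lambda=\{0\}$.

**Lemma 4.2.** *There is $D\ge1$ such that the following hold for all $a$, all $\lambda$ and all $Q\ge\beta(a)$.*

1. *At most $Q^D$ objects of a given level have both size and defect at most $Q$.*
2. *Suppose that two distinct objects of level $i$ have size at most $Q$ and defect at most $\epsilon\le Q^{-D}$. Then $i\le1$, and some object of level $i+1$ has size at most $Q^D$ and defect at most $Q^D\epsilon$.*

*Proof.* Write $x\preceq y$ for $x\le Q^{O(1)}y$, where the exponent depends only on $S$. We choose $D$ large in terms of these exponents.

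By Lemma 3.2, nonzero vectors in the lattices $\Lambda$, $\wedge^2\Lambda$ and $\wedge^2(\wedge^2\Lambda)$ have norm $\succeq1$. Hence any ball of radius $\preceq1$ contains $\preceq1$ of their points.

If $e_1,e_2$ is an orthonormal basis of $\mathcal T$, a generator of $\wedge^2(P\cap\Lambda)$ is
$$\xi_P=q_P\,(e_1+L_Pe_1)\wedge(e_2+L_Pe_2).\tag{4.2}$$

(1) At levels 0, 1 and 2 respectively, the vectors $m-\lambda h$, $m$ and $\xi_P$ have norm $\preceq1$. This gives the count.

(2) *Level 0.* If the objects are $m,m'$, take the primitive vector on the line through $m-m'$. It has size at most $2Q$ and defect at most $2\epsilon$.

*Level 1.* The vectors $m,m'$ are independent, so $\|m\wedge m'\|\succeq1$. Also
$$\|m\wedge m'-m_{\mathcal T}\wedge m'_{\mathcal T}\|\preceq\epsilon.$$
For $D$ large this gives $\|m_{\mathcal T}\wedge m'_{\mathcal T}\|\succeq1$. So $P=\operatorname{span}(m,m')$ is an object of level 2.

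Since $L_Pm_{\mathcal T}=m_0$ and $L_Pm'_{\mathcal T}=m'_0$, Cramer's rule gives $\|L_P\|\preceq\epsilon$. Clearly $q_P\le Q^2$. Finally, (4.2) and $\|\xi_P\|\succeq1$ give $q_P\succeq1$.

*Level 2.* Distinct planes $P,P'$ give independent vectors $\xi_P,\xi_{P'}\in\wedge^2\Lambda$. Their exterior product in $\wedge^2(\wedge^2\Lambda)$ therefore has norm $\succeq1$. By (4.2), both vectors have norm $\preceq1$ and lie within $\preceq\epsilon$ of the line $\wedge^2\mathcal T$. So the product has norm $\preceq\epsilon$. This is impossible for $D$ large. ∎

### The Margulis function

With $\kappa$ as in (D), set
$$\kappa_2=\max(D+1,\kappa+2),\qquad\kappa_i=(D+1)(16\kappa_{i+1}+1)\quad(i=1,0),\qquad\gamma_i=\frac1{8\kappa_i}.$$
These numbers do not depend on $N$.

Fix a strategy, and evaluate sizes and defects at $(a_k,\lambda_k)$. An object of level $i$ has *weight*
$$w_k=\Delta_k^{-\gamma_i}R_k^{-1/4}.$$
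It is *active* at time $k$ if $\Delta_k\le(\beta_kR_k)^{-\kappa_i}$. Let $U_{i,k}$ be the total weight of the active objects of level $i$, and put $U_{3,k}=0$.

**Lemma 4.3.** *If $N$ is large enough, then $\mathbb E_kw_{k+1}\le\frac14w_k$ for every strategy and every object.*

*Proof.* We first show that
$$\mathbb E_kR_{k+1}^{-1/2}\le CR_k^{-1/2}\tag{4.3}$$
with an absolute constant. At level 2 the size is constant. Level 1 is the case $\lambda_k\equiv0$ of level 0.

At level 0, write $\lambda_kh-m_{\mathcal T}=p[dx_{a_k}]+q[dy_{a_k}]$ and $x=j_{k+1}N^{-2}$. In the orthonormal basis at $a_{k+1}$, the vector $\lambda_{k+1}h-m_{\mathcal T}$ has coordinates
$$\big(p/N,\ N(q-px+d)\big),\qquad d=N^k(\lambda_{k+1}-\lambda_k)\in[-1,1].$$
Whatever $d$ is,
$$R_{k+1}\ge\max(|q-px|,\,|p|/N)\ge\tfrac12|q-px'|\qquad\text{for all }x'\in[x,x+N^{-2}].$$
Since $R_{k+1}\ge1$ and $\int_0^1|q-px'|^{-1/2}dx'\le C(p^2+q^2)^{-1/4}$, we get (4.3).

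Now $2\gamma_i\le1/8$, so (3.4) and Jensen's inequality give
$$\mathbb E_k\Delta_{k+1}^{-2\gamma_i}\le\eta_N^{16\gamma_i}\Delta_k^{-2\gamma_i}.$$
By Cauchy–Schwarz, $\mathbb E_kw_{k+1}\le C\eta_N^{8\gamma_i}w_k$. ∎

Fix $N$ so that Lemma 4.3 and (3.3) hold. Constants may now depend on $N$, but not on the strategy.

**Lemma 4.4.** *For $i=0,1,2$,*
$$\mathbb E_kU_{i,k+1}\le\tfrac14U_{i,k}+U_{i+1,k}+C\beta_k.$$

*Proof.* Call an object of level $i$ *entering* if it is inactive at time $k$ but active at time $k+1$ for some value of $j_{k+1}$. By Lemma 4.3, it suffices to bound the total weight $w_k$ of the entering objects by $U_{i+1,k}+C\beta_k$.

In one step, $\beta$, $R$ and $\Delta$ change by bounded factors. So an entering object satisfies
$$(\beta_kR_k)^{-\kappa_i}<\Delta_k\le C(\beta_kR_k)^{-\kappa_i}.$$
The first inequality gives
$$w_k\le\beta_k^{1/8}R_k^{-1/8}.\tag{4.4}$$

For $l\ge1$, let shell $l$ consist of the entering objects with $2^{l-1}\le R_k<2^l$, and put $Q=2^l\beta_k$. These objects have size at most $Q$ and defect at most $C_1Q^{-\kappa_i}$, for a constant $C_1$. There are three kinds of shell.

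*Shells with $Q<C_1$.* By Lemma 4.2(1), applied with $C_1$ in place of $Q$, together they contain boundedly many objects. They contribute at most $C\beta_k$.

*Shells with at most one object.* By (4.4), together they contribute at most $\sum_l\beta_k^{1/8}2^{-(l-1)/8}\le C\beta_k$.

*Shells with $Q\ge C_1$ and at least two objects.* The defects in such a shell are at most $Q^{1-\kappa_i}\le Q^{-D}$. By Lemma 4.2(2), we have $i\le1$, and there is an object of level $i+1$ with
$$R_k\le Q^D,\qquad\Delta_k\le Q^{D+1-\kappa_i}=Q^{-16(D+1)\kappa_{i+1}}.$$
This object is active, because $\beta_kR_k\le Q^{D+1}$. Its weight is at least $Q^{2(D+1)-D/4}\ge Q^{D+2}$. Hence $U_{i+1,k}\ge Q^{D+2}$.

By Lemma 4.2(1) and (4.4), the shell contributes at most $Q^{D+1}\le2^{-l}U_{i+1,k}$. Summing over $l$ completes the proof. ∎

**Lemma 4.5.** *$U_{0,0}+U_{1,0}+U_{2,0}\le C(1+|\lambda_0|)^C$.*

*Proof.* An active object of level 0 and size $R$ has $\|m_0\|\le CR^{-\kappa_0}$ and $\|m\|\le C(1+|\lambda_0|)R$. By (D),
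$$R^{\kappa_0-\kappa}\le C(1+|\lambda_0|)^\kappa.$$
So $R$ is polynomially bounded in $1+|\lambda_0|$. The same is then true of the number of such objects, by Lemma 4.2(1), and of their weights, by (D). Level 1 is the same with $\lambda_0=0$.

If $P$ is an active plane of size $R$, Minkowski's theorem gives a nonzero $m\in P\cap\Lambda$ with $\|m_{\mathcal T}\|\le2R$. Then $\|m_0\|\le CR^{1-\kappa_2}$ and $\|m\|\le CR$. Since $\kappa_2\ge\kappa+2$, condition (D) bounds $R$. So only finitely many planes are active. ∎

*Proof of Proposition 4.1.* Put
$$V_k=U_{0,k}+4U_{1,k}+16U_{2,k}+C_2\beta_k,$$
with $C_2\ge1$ large. Lemma 4.4 and (3.3) give $\mathbb E_kV_{k+1}\le\frac12V_k+B$, with $B$ independent of the strategy. By Lemma 3.4 with $\varepsilon=1/2$, and Lemma 4.5, there is $M_1$ such that $V_k\le M_1$ for at least $n/2$ times $k<n$, outside a set of the stated probability.

At such a time $\beta_k\le M_1$. Suppose that (4.1) fails for some $m$ and $\lambda$, with $\delta_1\le1$. As an object of level 0, $m$ then has $R_k\le3$ and $\Delta_k\le\delta_1$. If $\delta_1\le(3M_1)^{-\kappa_0}$, it is active, so
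$$V_k\ge3^{-1/4}\delta_1^{-\gamma_0}.$$
For $\delta_1$ small this contradicts $V_k\le M_1$. ∎

## 5. All frequencies at once

Let $S$ be arbitrary, and fix $N$ so that (3.3) holds. If $S$ is Diophantine, also require that Proposition 4.1 holds. Choose further constants in the following order.

1. Take $\varepsilon\in(0,1/8]$ small, as specified below.
2. Take $M$ as in Lemma 3.4 for the process $\beta_k$ and this $\varepsilon$. In the Diophantine case also take $M\ge M_1$.
3. Take $\ell\in(0,1)$ such that, on $\{\beta\le M\}$, nonzero elements of $H_{\mathbb Z}$ have norm greater than $\ell$, and elements of $H_{\mathbb Z}\setminus\Lambda$ have distance greater than $\ell$ from $W$. This is possible by (β1), since $W$ is flat and rational.
4. Put $\rho=\ell/(4N)$ and take $0<\delta\le\rho/2$. In the Diophantine case also take $\delta\le\delta_1$.

A time $k$ is *good for $\lambda$* if $\beta_k\le M$ and $\operatorname{dist}_k(\lambda h,H_{\mathbb Z})>\delta$. Let $\Xi_n(r)$ be the set of $\lambda$ with $|\lambda|\le N^{\varepsilon n}$ that have fewer than $\varepsilon n$ good times $k<n$.

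Call $r$ *$n$-recurrent* if $\beta_k>M$ for fewer than $\varepsilon n$ times $k<n$. By Lemma 3.4,
$$\mathbb P(r\text{ is not $n$-recurrent})\le Ce^{-\varepsilon n/10}.\tag{5.1}$$

An *$n$-code* consists of a number $\lambda_0\in\rho\mathbb Z$ with $|\lambda_0|\le N^{\varepsilon n}+1$, and of letters
$$d_1,\dots,d_{n-1}\in\{*\}\cup\{-N,\dots,N\},$$
at most $2\varepsilon n$ of which differ from $*$. A code defines a strategy as follows.

- If $d_k\ne*$, set $\lambda_k=\lambda_{k-1}+d_k\rho N^{-k}$.
- If $d_k=*$, let $\lambda_k$ be the smallest minimizer of $\mu\mapsto\operatorname{dist}_k(\mu h,H_{\mathbb Z})$ on the interval $|\mu-\lambda_{k-1}|\le\rho N^{1-k}$.
- For $k\ge n$, keep $\lambda_k$ constant.

The number of $n$-codes is at most $Ce^{\vartheta(\varepsilon)n}$, where
$$\vartheta(\varepsilon)=\varepsilon\log N+2\varepsilon\log(2N+1)-2\varepsilon\log(2\varepsilon)-(1-2\varepsilon)\log(1-2\varepsilon).$$
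This exponent tends to zero with $\varepsilon$ and does not involve $M$ or $\rho$. We choose $\varepsilon$ so that $e^{\vartheta(\varepsilon)}\le N^{1/4}$. In the Diophantine case we also require $e^{\vartheta(\varepsilon)}N^{C_0\varepsilon}\le e^{1/40}$.

**Lemma 5.1.** *If $r$ is $n$-recurrent and $\lambda\in\Xi_n(r)$, then some $n$-code satisfies $|\lambda-\lambda_k(r)|\le\rho N^{-k}$ for all $k<n$.*

*Proof.* Choose $\lambda_0$ within $\rho$ of $\lambda$, and continue by induction. If $\beta_k>M$, or if $k$ is good for $\lambda$, choose an integer letter $d_k$ that gives the required bound. This happens at most $2\varepsilon n$ times.

Otherwise take $d_k=*$. There is $m\in H_{\mathbb Z}$ with $\|\lambda h-m\|_k\le\delta$. By minimality there is also $m'\in H_{\mathbb Z}$ with $\|\lambda_kh-m'\|_k\le\delta$. Since $|\lambda-\lambda_k|\le2\rho N^{1-k}$,
$$\|m-m'\|_k\le2\rho N+2\delta<\ell.$$
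So $m=m'$, and $N^k|\lambda-\lambda_k|\le2\delta\le\rho$. ∎

**Proposition 5.2.** *For every $r$ outside a set of Hausdorff dimension less than one, the following hold for all large $n$.*

1. *$r$ is $n$-recurrent, and $\Xi_n(r)$ is covered by $CN^{n/4}$ intervals of length $2N^{1-n}$.*
2. *If $S$ is Diophantine, then $\Xi_n(r)\subset(-N^{-\varepsilon n},N^{-\varepsilon n})$.*

*Proof.* Let $\mathcal B_n$ be the set of $r$ that are not $n$-recurrent. In the Diophantine case, add those $r$ for which the conclusion of Proposition 4.1 fails for the strategy of some $n$-code. By (5.1) and a union bound,
$$\mathbb P(\mathcal B_n)\le Ce^{-\varepsilon n/10}+Ce^{-n/40}\le Ce^{-cn}.$$
Membership in $\mathcal B_n$ depends only on the first $n$ digits. So $\mathcal B_n$ is a union of at most $CN^{2n}e^{-cn}$ intervals of length $N^{-2n}$, and
$$\dim_H\big(\limsup\mathcal B_n\big)\le1-\frac c{2\log N}.$$

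Let $r\notin\mathcal B_n$ and $n\ge4$. Statement (1) follows from Lemma 5.1 with $k=n-1$.

For (2), suppose that $\lambda\in\Xi_n(r)$ and $|\lambda|\ge N^{-\varepsilon n}$. Take the code given by Lemma 5.1. For at least $n/2$ times $k<n$ we have $\beta_k\le M$, and $\lambda h$ is more than $\delta$ away from $\Lambda\setminus\{0\}$. At these times it is also more than $\delta$ away from $H_{\mathbb Z}\setminus\Lambda$, by the choice of $\ell$. If moreover $k\ge\varepsilon n$, then $\|\lambda h\|_k\ge1>\delta$.

So $\lambda$ has at least $n/2-\varepsilon n-1\ge\varepsilon n$ good times, a contradiction. ∎

## 6. Proofs of the main results

The vertical flow on $u_rS$ is the flow with velocity $(-r,1)$ on $S$. As $r$ runs over $[0,1)$, these directions fill an arc of length $\pi/4$. Rotating $S$ does not change $\mathcal T$, and a constant change of speed only rescales $T$, $\lambda$ and $s$. So it suffices to prove (c) and Theorem C for these flows.

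Fix $r$ as in Proposition 5.2. Let $T$ be large and put $n=\lfloor\log_NT\rfloor$. Apply Proposition 2.2 to $Y=u_rS$ at times $k\tau$ with $k<n$. By (3.1) and (3.2), a good time for $\lambda$ satisfies its hypotheses, with a fixed compact set and with $\delta/2$ in place of $\delta$. For $\lambda=0$, every time with $\beta_k\le M$ does. So there is $\alpha_1>0$, independent of $r$, such that
$$\mathcal E(\lambda,T)\le CT^{-\alpha_1}\quad\text{if }\lambda=0,\text{ or if }|\lambda|\le N^{\varepsilon n}\text{ and }\lambda\notin\Xi_n(r).\tag{6.1}$$

We need three elementary estimates. Integration by parts gives, for $T\ge1$,
$$\mathcal E(\lambda,T)\le1/|\lambda|.\tag{6.2}$$
Cutting the orbit into pieces of length $T'\le T$ gives
$$\mathcal E(\lambda,T)\le\mathcal E(0,T')+2\pi|\lambda|T'+T'/T.\tag{6.3}$$

For the third, let $\|F\|_{\rm Lip}\le1$ and put $F_0(\zeta)=\int_SF(z,\zeta)\,dz$. The time average of $F_0$ is within $C/(|s|T)$ of $\int F$. The Fejér mean of order $J$ of $F-F_0$, in the variable $\zeta$, approximates $F-F_0$ uniformly within $CJ^{-1/2}$. It has the form $\sum_{|j|\le J}f_j(z)e^{2\pi ij\zeta}$, with $\int f_j=0$ and $\|f_j\|_{\rm Lip}\le2$. Hence
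$$\left|\frac1T\int_0^TF\circ\Phi_t^{\theta,s}\,dt-\int F\right|\le C\Big(\frac1{|s|T}+J^{-1/2}+J\max_{|j|\le J}\mathcal E(js,T)\Big).\tag{6.4}$$

### Proof of Theorem A

**(a) ⇒ (c).** For $N^{-\varepsilon n}\le|\lambda|\le N^{\varepsilon n}$, use (6.1) and Proposition 5.2(2). For larger $|\lambda|$, use (6.2). For smaller $|\lambda|$, use (6.3) with $T'=T^{\varepsilon/2}$, together with (6.1) at $\lambda=0$. Bounded values of $T$ are absorbed in $C_\theta$.

**(c) ⇒ (b).** Take $J=\lceil T^{\alpha/2}\rceil$ in (6.4).

**(b) ⇒ (c).** For $|\lambda|\ge T^{-1/2}$, take $F=f(z)e^{2\pi i\zeta}$ and $s=\lambda$. For $\lambda=0$, take $F=f(z)$ and $s=1$. For the remaining $\lambda$, use (6.3) with $T'=T^{1/4}$.

**(c) ⇒ (d).** Let $\sigma_f$ be the spectral measure of $f$, so that $\langle f\circ\phi_t,f\rangle=\int e^{2\pi i\lambda t}d\sigma_f(\lambda)$. Then
$$\frac1T\int_{-T}^T\Big(1-\frac{|t|}T\Big)|\langle f\circ\phi_t,f\rangle|^2dt=\int\big\|T^{-1}I_T^{-\lambda}f\big\|_2^2\,d\sigma_f(\lambda)\le C\|f\|_{\rm Lip}^4T^{-2\alpha}.$$
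Restrict the integral on the left to $[0,T/2]$.

**(d) ⇒ (e)** is immediate.

**(e) ⇒ (a).** Let $0\ne m\in H_{\mathbb Z}$ and write $m_{\mathcal T}=[p\,dx+q\,dy]$. Fix smooth closed forms that vanish near $\Sigma$ and represent a basis of $H$. Using them, represent $m_0$ by a form $\chi$ with $\sup|\chi|\le C\|m_0\|$. Since $m$ is integral, the function
$$u(z)=\exp\Big(2\pi i\int_{z_0}^z(p\,dx+q\,dy+\chi)\Big)$$
is well defined. It satisfies $\|u\|_{\rm Lip}\le C\|m\|$, and for some $\lambda\in\mathbb R$,
$$|u\circ\phi_t-e^{2\pi i\lambda t}u|\le C\|m_0\|t.$$

The map $u$ is not null-homotopic, so it is onto the unit circle. Hence $f=u-\int u$ has modulus at least one at some point, and the Lipschitz bound gives $\|f\|_2^2\ge c\|m\|^{-2}$. Moreover,
$$|\langle f\circ\phi_t,f\rangle|\ge|\langle u\circ\phi_t,u\rangle|-\Big|\int u\Big|^2\ge\|f\|_2^2-C\|m_0\|t.$$

Apply polynomial weak mixing with $T=(C'\|m\|)^{8/\alpha}$, where $C'$ is large. It gives some $t\le T$ with $|\langle f\circ\phi_t,f\rangle|\le\frac12\|f\|_2^2$. Therefore $\|m_0\|\ge c\|m\|^{-2-8/\alpha}$, which is (D). ∎

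### Proof of Theorem C

Let $\Omega_n$ be the set of $s$ such that $js\in\Xi_n(r)$ for some integer $j$ with $1\le|j|\le N^{\varepsilon n/2}$. By Proposition 5.2(1), for large $n$ it is covered by $CN^{n/2}$ intervals of length $2N^{1-n}$. So $\limsup\Omega_n$ has Hausdorff dimension at most $1/2$.

Let $s\ne0$ lie outside this set. For large $T$, estimate (6.1) applies to every $\lambda=js$ with $|j|\le N^{\varepsilon n/2}$. Now use (6.4) with $J=\lceil T^{\min(\alpha_1/2,\,\varepsilon/4)}\rceil$. ∎

### Proof of Corollary B

Suppose that $\mathcal T$ lies in a subspace $U\subset H$ defined over a real number field, and that $U\cap H_{\mathbb Z}=\{0\}$. Cut out $U$ by finitely many linear forms with algebraic integer coefficients. For each $0\ne m\in H_{\mathbb Z}$, one of these forms takes a nonzero value at $m$. That value has field norm at least one in absolute value, and its conjugates are $O(\|m\|)$. This gives (D).

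In case (3), take $U=\mathcal T$.

Next suppose that $S$ has an orientation-preserving affine automorphism $\Psi$ whose derivative has irrational trace $t$. Take
$$U=\ker\big(\Psi^*+(\Psi^*)^{-1}-t\big).$$
It contains $\mathcal T$, by Cayley–Hamilton. It is an eigenspace of an integer matrix for an irrational eigenvalue. So it is defined over a number field and contains no nonzero integer vector.

In case (1), such an automorphism exists because the trace field of a non-arithmetic lattice surface is not $\mathbb Q$ [GJ]. For regular polygons see [AD].

In case (2), let $2q$ be the order of the dihedral group generated by the linear parts of the reflections in the sides. All angles are multiples of $\pi/q$, so $q\notin\{1,2,3,4,6\}$. The unfolding has an automorphism whose derivative is the rotation by $2\pi/q$. Its trace $2\cos(2\pi/q)$ is irrational. ∎
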